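# Settling the Round Complexity of Submodular Combinatorial Auctions

Claude

*Autonomous unpublished manuscript*

## Abstract

In a combinatorial auction, $m$ items are divided among bidders with private valuations. In each round, all bidders simultaneously write messages of polynomial length on a blackboard. A planner who sees only the board must then output an allocation of approximately maximum welfare.

Dobzinski, Nisan, and Oren gave an $\widetilde O(r\cdot m^{1/(r+1)})$-approximation in $r$ rounds, and Assadi showed that an exponent of order $1/r$ is unavoidable for XOS bidders. For submodular bidders, super-constant lower bounds were known for one round only. Even a constant-factor approximation in two rounds had not been ruled out.

We prove that every $r$-round protocol with $C$-bit messages has approximation ratio
$$\Omega\left(\frac{m^{1/(9r+1)}}{r\cdot\log (mC)}\right),$$
even if every valuation is the rank function of a matroid.

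This is optimal up to a constant factor in $r$ and logarithmic factors. In particular, $\Theta(\log m/\log\log m)$ rounds are necessary and sufficient for a polylogarithmic approximation with submodular, gross substitutes, or matroid rank bidders. The proof embeds pointer chasing into random sets, following Assadi and Sundaresan's lower bound for streaming set cover. It also introduces a way to nest submodular functions whose cost per level does not grow with the depth.

## 1 Introduction

A combinatorial auction has $m$ items and $n$ bidders. Bidder $i$ has a monotone valuation $v_i$ on sets of items, with $v_i(\emptyset)=0$. The goal is to choose disjoint bundles $S_1,\dots,S_n$ that maximize the welfare $\sum_i v_i(S_i)$. We denote the optimum by $\mathrm{opt}$. The standard classes of complement-free valuations form a chain:
$$\text{matroid rank}\subset\text{gross substitutes}\subset\text{submodular}\subset\text{XOS}\subset\text{subadditive}.$$
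With unlimited interaction, polynomial communication gives a $2$-approximation for subadditive bidders [Fei09] and an exact optimum for gross substitutes bidders [NS06].

Dobzinski, Nisan, and Oren [DNO14] asked how much interaction is needed. They proved that one round cannot give an $m^{1/4-\varepsilon}$-approximation for XOS bidders. They also gave an $r$-round $\widetilde O(r\cdot m^{1/(r+1)})$-approximation for subadditive bidders. Their first two open questions were to understand submodular or gross substitutes bidders in one round, and

> *"to prove lower bounds on the approximation ratio achievable by $k$-round protocols."*

Later work addressed these questions separately.

**Many rounds.** Alon, Nisan, Raz, and Weinstein [ANRW15] and Braverman and Oshman [BO17] proved multi-round lower bounds for unit-demand bidders. These concern short messages, since such a bidder can write down its whole valuation in polynomially many bits. For polynomial-length messages, Assadi [Ass17] proved a lower bound of $m^{\Omega(1/r)}/r$. His construction uses XOS valuations that are not submodular.

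**Submodular bidders.** Dobzinski, Ron, and Vondrák [DRV22] proved a one-round lower bound of $m^{1/16}$ for gross substitutes. For two or more rounds, the strongest bound we know of for submodular bidders is a constant of about $1.22$, which holds for any number of rounds [DV13]. It therefore remained possible that submodularity reduces the required interaction from nearly $\log m$ rounds to two.

### 1.1 Our Contributions

We show that matroid rank bidders already need asymptotically as many rounds as subadditive ones.

> **Theorem 1.** Let $m\ge2$ and $r,C\ge1$. Consider a randomized $r$-round protocol with $C$-bit messages for auctions with $m$ items and at most $m$ bidders, each with a matroid rank valuation. Suppose that it has one of the following guarantees on all such auctions:
>
> (a) it outputs an allocation of expected welfare at least $\mathrm{opt}/\alpha$; or
>
> (b) it outputs a number in $[\mathrm{opt}/\alpha,\ \mathrm{opt}]$ with probability at least $2/3$.
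>
> Then, with an absolute hidden constant,
> $$\alpha=\Omega\left(\frac{m^{1/(9r+1)}}{r\cdot\log(mC)}\right).$$

The theorem has the following consequences and limits (see also Table 1).

- Together with the protocol of [DNO14], it shows that the best ratio for a fixed number $r$ of rounds is $m^{\Theta(1/r)}$ for every class in the chain above. We do not determine the constant in this exponent.
- For every class in the chain, a polylogarithmic approximation with polynomial communication takes $\Theta(\log m/\log\log m)$ rounds. The lower bound also holds for messages of length $2^{\mathrm{polylog}(m)}$.
- For fixed $r$ and $\varepsilon>0$, a ratio of $m^{1/(9r+1)-\varepsilon}$ requires $\exp(\Omega(m^\varepsilon))$ bits.
- With matroid rank bidders, $\mathrm{opt}$ is the rank of the union of their matroids. So the theorem is also a round lower bound for distributed matroid union.
- The theorem cannot extend to coverage valuations. These have $(1+\varepsilon)$-approximate sketches of polynomial size [BDF+12], so one round suffices.

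| Reference | Bound | Valuations | Rounds | Ratio |
|---|---|---|---|---|
| [DNO14] | upper | subadditive | $r$ | $\widetilde O(r\cdot m^{1/(r+1)})$ |
| [DNO14] | lower | XOS | $1$ | $m^{1/4-\varepsilon}$ |
| [Ass17] | lower | XOS | $r$ | $m^{\Omega(1/r)}/r$ |
| [DV13] | lower | submodular | any | $\approx1.22$ |
| [DRV22] | lower | gross substitutes | $1$ | $m^{1/16}$ |
| **This work** | lower | **matroid rank** | $r$ | $\Omega\big(m^{1/(9r+1)}/(r\log m)\big)$ |

*Table 1: Approximation ratios with polynomial communication.*

### 1.2 Our Techniques

The nearest earlier results are [Ass17] and [DRV22]. In [Ass17], a bidder receives exponentially many $(r-1)$-round instances on sets of items with small intersections, and takes the maximum of their valuations. A maximum of XOS functions is XOS, but a maximum of submodular functions need not be submodular. The bound of [DRV22] uses the matroids of Balcan and Harvey [BH11], in which each of exponentially many sets can be given high or low rank at will. This hides one bit behind each set, whereas a recursion has to hide an entire valuation.

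**Our approach.** We take our plan from the set cover lower bound of Assadi and Sundaresan [AS26]. They attach a public random set to each possible value of a pointer, and arrange that the input restricted to this set encodes the next pointer. There is then a single inner instance, whose universe stays unknown until a pass has been spent on finding it.

We do the same with valuations. Each bidder turns its pointer tables into one submodular function. Restricted to the random set $A_z$, this function is approximately a sum of copies of the next-level function for table entry $z$. To make only the correct $A_z$ matter, we map everything outside it to a small pool of items for which all bidders compete. This last device comes from [DNO14, ANRW15, Ass17].

The new work is in preserving submodularity. Call a submodular function a *roof* of a family of functions if its marginal values dominate those of every member. We prove two lemmas.

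1. **Selection** (Lemma 3.5). Suppose a family is bounded by $t$ and has a roof bounded by $\kappa t$. Then its members can be hidden behind the sets $A_z$ in one submodular function, at a cost in ground set size that is polynomial in $\kappa$. This extends the truncated-minimum construction of [BH11] from bits to functions.
2. **Rebuilding the roof** (Lemma 3.6). The resulting functions need a roof of their own for the next step. The obvious choice at least squares $\kappa$, which would yield only $\Omega(\log\log m)$ rounds. We build a roof with the *same* $\kappa$, using the fact that any few of the random universes nearly cover the ground set.

Every level therefore multiplies the number of items by the same factor, which gives the exponent $\Omega(1/r)$.

## 2 Preliminaries

We write $[K]=\{1,\dots,K\}$. For $S\subseteq U\times I$ and $u\in U$, the *slice* $S_u$ is $\{a\in I:(u,a)\in S\}$. We use the Chernoff bound in the following form: a binomial variable with mean $\mu$ is at least $3\mu$ with probability at most $\exp(-\mu)$.

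**Protocols.** In each round, every player writes a $C$-bit string that depends on its input and on the earlier rounds. The output is a function of the transcript. A randomized protocol is a distribution over deterministic ones.

**Polymatroids.** By a *polymatroid* on $I$ we mean a monotone submodular function $f:2^I\to\mathbb Z_{\ge0}$ with $f(\emptyset)=0$. For any set functions $f$ and $g$, write $f\preceq g$ if $g-f$ is monotone. This relation is transitive, and it implies $f\le g$ when $f(\emptyset)=g(\emptyset)$. Maxima and minima of monotone functions are monotone, which gives the following.

**Fact 2.1.** If $f_a\preceq g$ for all $a$, then $\min_a f_a\preceq g$. If $f\preceq g_a$ for all $a$, then $f\preceq\min_a g_a$.

**Proposition 2.2** ([Edm70]). If $f$ is a polymatroid, then $v(S)=\min_{S'\subseteq S}\big(f(S')+|S\setminus S'|\big)$ is the rank function of a matroid.

**Pointer chasing.** In our variant, every player has a table at every level. The true entry of a table contains only a share of the next pointer.

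**Definition 2.3.** Fix integers $q,\gamma\ge2$, a finite set $U$, and subsets $A_1,\dots,A_K\subseteq U$. For $\beta\in\{0,1\}$, the *shared pointer chasing* distribution $\mathsf{SPC}_\beta$ is defined as follows.

- There are $n=\gamma q^r$ players, indexed by $i=(i_1,\dots,i_{r+1})\in\mathbb Z_q^r\times\mathbb Z_\gamma$.
- Pointers $z_1,\dots,z_r\in[K]$, masks $\sigma_1,\dots,\sigma_r\in\mathbb Z_q^U$, and a target $\theta\in\mathbb Z_\gamma$ are drawn independently and uniformly. We set $z_0=1$.
- The *shares* of player $i$ are
$$Y^i_j=\sigma_j+i_j\cdot\mathbf 1_{A_{z_j}}\in\mathbb Z_q^U\quad(j\in[r]),\qquad Y^i_{r+1}=\theta+\beta\cdot i_{r+1}\in\mathbb Z_\gamma .$$
- The input of player $i$ consists of tables $T^i_1,\dots,T^i_r:[K]\to\mathbb Z_q^U$ and $T^i_{r+1}:[K]\to\mathbb Z_\gamma$. We set $T^i_j(z_{j-1})=Y^i_j$ for all $j\in[r+1]$. All other entries are uniform and independent of everything else.

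The shares of any one player are uniform and independent of the pointers. Hence each player's input, taken alone, is uniform.

**Proposition 2.4.** For every deterministic $r$-round protocol with $C$-bit messages, there is a distribution $\nu$ on transcripts with the following property. Under each of $\mathsf{SPC}_0$ and $\mathsf{SPC}_1$, the pair (transcript, $\theta$) is within total variation distance
$$\varepsilon:=3\cdot2^r\cdot n\cdot\sqrt{\frac{2nrC+\log_2K}{K}}$$
of the product of $\nu$ and the uniform distribution on $\mathbb Z_\gamma$.

We prove this in Appendix A, by a round elimination argument in the spirit of [ANRW15, Ass17].

## 3 Proof of the Main Result

Let $\mathcal A$ be an auction protocol as in Theorem 1. We show how the players of shared pointer chasing can turn their tables into matroid rank valuations without communicating. If $\alpha$ were too small, running $\mathcal A$ on these valuations would contradict Proposition 2.4.

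### 3.1 Protocol for Shared Pointer Chasing

**Parameters.** Let
$$K=(mC)^{20},\qquad\Lambda=\lceil\ln K\rceil,\qquad\gamma=\left\lfloor\frac{m^{1/(9r+1)}}{7\Lambda}\right\rfloor .$$
If $\gamma<3$, then Theorem 1 follows from $\alpha\ge1$. So assume $\gamma\ge3$, and set
$$\tau=6\gamma\Lambda,\qquad\kappa=8\Lambda\tau^2,\qquad k=12\gamma^2\kappa,\qquad L=2\Lambda k,\qquad q=\gamma k.\tag{1}$$

The elements of $U=[L]\times[k]$ are called *slots*, and those of $X=[L]\times\mathbb Z_q$ are called *blocks*. In both cases the first coordinate is the *row*. The set of items is
$$M=X^r\times\mathbb Z_\gamma,\qquad m_0:=|M|=\gamma(Lq)^r=nL^r .$$
Since $Lq=2\cdot3456^2\,\gamma^9\Lambda^7\le(7\gamma\Lambda)^9$, we have $n\le m_0\le m$. The remaining $m-m_0$ items are loops in every matroid, and we ignore them.

#### Construction of the public sets

> **Part (1) of the protocol.** The players agree in advance on sets $A_1,\dots,A_K\subseteq U$. Each contains exactly one slot from every row, and
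> $$|A_z\cap A_{z'}|\le d:=3L/k\qquad\text{for all }z\ne z'.$$
> These are the sets used in Definition 2.3.

**Claim 3.1.** Such sets exist.

*Proof.* Choose the slot of each set in each row independently and uniformly. Then $|A_z\cap A_{z'}|$ is binomial with mean $L/k=2\Lambda$. It exceeds $d$ with probability at most $\exp(-2\Lambda)\le K^{-2}$, and there are fewer than $K^2$ pairs. ∎

For $Z\subseteq[K]$, let $A(Z)=\bigcup_{z\in Z}A_z$. A vector $Y\in\mathbb Z_q^U$ sends each slot $u=(\ell,s)$ to the block
$$Y[u]:=(\ell,Y(u))$$
in the same row.

**Definition 3.2.** A table $T:[K]\to\mathbb Z_q^U$ is *good* if it satisfies both conditions below.

- **(G1)** For every $y\in[K]$ and $x\in X$, at most $3\Lambda$ slots $u$ have $T(y)[u]=x$.
- **(G2)** Let $J\subseteq[K]$ have size $\tau$, and for each $y\in J$ let $Z_y\subseteq[K]$ have size at most $2\gamma$. For every such choice, all but at most $4\gamma\tau$ blocks equal $T(y)[u]$ for some $y\in J$ and $u\notin A(Z_y)$.

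**Claim 3.3.** A uniformly random table is good with probability at least $1-2/K$.

*Proof.* For fixed $y$ and $x$, condition (G1) fails with probability at most $\binom{k}{3\Lambda}q^{-3\Lambda}\le\gamma^{-3\Lambda}\le K^{-3}$. There are $K|X|\le K^2$ such pairs.

For (G2), put $\rho=4\gamma\tau$. Fix $J$, the sets $Z_y$, and a set of $\rho$ blocks, of which $\rho_\ell$ lie in row $\ell$. For each $y\in J$, every row has at least $k-2\gamma\ge k/2$ slots outside $A(Z_y)$. These slots are sent to independent uniform blocks of their rows. The probability that all of them miss the fixed blocks is at most
$$\prod_{\ell}(1-\rho_\ell/q)^{\tau k/2}\le\exp\left(-\frac{\tau\rho}{2\gamma}\right)=\exp(-3\Lambda\rho)\le K^{-3\rho}.$$
There are at most $K^\tau(K+1)^{2\gamma\tau}\le K^\rho$ choices of $J$ and the sets $Z_y$, and at most $|X|^\rho\le K^\rho$ choices of the blocks. So (G2) fails with probability at most $1/K$. ∎

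#### Adding one level

The valuations are built one table at a time, starting from the last. The following definition is the invariant of the construction.

**Definition 3.4.** For a positive integer $t$, a *$t$-system* on $I$ is a family of polymatroids $f_1,\dots,f_K\le t$ on $I$ that has a *roof*. A roof is a polymatroid $g\le\kappa t$ on $I$ such that $f_z\preceq g$ for all $z$.

**Lemma 3.5 (Selection).** Let $(f_z)$ be a $t$-system on $I$ with roof $g$. There is a polymatroid $H\le Lt$ on $U\times I$ with the following properties.

1. For every $z\in[K]$ and $S\subseteq A_z\times I$,
$$\sum_{u\in A_z}f_z(S_u)\ \le\ H(S)\ \le\ \sum_{u\in A_z}f_z(S_u)+\frac{Lt}{\gamma}.$$
2. $H\preceq\big(S\mapsto\sum_{u\in U}g(S_u)\big)$.
3. If $H(S)<Lt$, then some $Z\subseteq[K]$ with $|Z|\le2\gamma$ satisfies $\sum_{u\notin A(Z)}g(S_u)<Lt$.

*Proof.* Let $b=Lt/\gamma$, which is an integer. For $Z\subseteq[K]$, let $c_u=c_u(Z)$ be the number of $z\in Z$ with $u\in A_z$. Define
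$$h_u(S,Z)=\begin{cases}g(S_u)&\text{if }c_u=0,\\ f_z(S_u)&\text{if }c_u=1,\text{ where }z\in Z\text{ and }u\in A_z,\\ -\kappa t\binom{c_u}{2}&\text{if }c_u\ge2,\end{cases}$$
and
$$\Phi(S,Z)=b|Z|+\sum_{u\in U}h_u(S,Z),\qquad H(S)=\min\Big\{Lt,\ \min_{|Z|\le2\gamma}\Phi(S,Z)\Big\}.$$

*The function $\Phi$ is jointly submodular.* Regard $(S,Z)$ as a subset of the disjoint union of $U\times I$ and $[K]$. The term $b|Z|$ is modular. So it suffices to check, for each $h_u$, that adding one element never increases the marginal value of another. Only the elements of $\{u\}\times I$ and the indices $z$ with $u\in A_z$ affect $h_u$. There are three cases.

- *Two elements of $\{u\}\times I$.* For fixed $Z$, the function $h_u$ is submodular in $S$.
- *One element of $\{u\}\times I$ and one index.* Adding the index replaces $g$ by $f_z\preceq g$, or a monotone $f_z$ by a constant, or a constant by a constant. No marginal value increases.
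- *Two indices $z,z'\notin Z$.* We need
$$h_u(S,Z\cup\{z,z'\})+h_u(S,Z)\le h_u(S,Z\cup\{z\})+h_u(S,Z\cup\{z'\}).$$
If $c_u(Z)=0$, the left side is $-\kappa t+g(S_u)\le0$ and the right side is nonnegative. If $c_u(Z)=1$, the left side is at most $-3\kappa t+t$ and the right side is $-2\kappa t$. If $c_u(Z)\ge2$, the inequality is the convexity of $\binom c2$.

*The negative terms are small.* By (1), $\kappa td=b/(4\gamma)$. Also,
$$\sum_u\binom{c_u}{2}=\sum_{\{z,z'\}\subseteq Z,\ z\neq z'}|A_z\cap A_{z'}|\le\frac{d|Z|^2}{2}.$$
Therefore
$$\Phi(S,Z)\ \ge\ \frac{b|Z|}{2}+\sum_{u:\,c_u\le1}h_u(S,Z)\qquad\text{whenever }|Z|\le4\gamma.\tag{2}$$
All terms on the right are nonnegative. In particular, $\Phi(S,Z)\ge Lt$ when $2\gamma<|Z|\le4\gamma$. It follows that
$$H(S)\le\Phi(S,Z)\qquad\text{whenever }|Z|\le4\gamma.\tag{3}$$

*The function $H$ is a polymatroid.* It is integral and monotone, it is nonnegative by (2), and $H(\emptyset)\le\Phi(\emptyset,\emptyset)=0$. Now take two sets $S$ and $S'$. If one of them has value $Lt$, the submodular inequality follows from monotonicity and $H\le Lt$. Otherwise, let $Z$ and $Z'$ attain their minima. Joint submodularity and (3) give
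$$H(S)+H(S')\ge\Phi(S\cup S',Z\cup Z')+\Phi(S\cap S',Z\cap Z')\ge H(S\cup S')+H(S\cap S').$$

*The three properties.* The upper bound in Property 1 equals $\Phi(S,\{z\})$. For the lower bound, note first that $\sum_{u\in A_z}f_z(S_u)\le Lt$. Now fix $Z$ with $|Z|\le2\gamma$. At most $d|Z|$ slots of $A_z$ lie in $A(Z\setminus\{z\})$. Every other slot $u\in A_z$ has $c_u\le1$ and $h_u(S,Z)\ge f_z(S_u)$, because $g\ge f_z$. By (2) and $td\le b/2$,
$$\Phi(S,Z)\ge\frac{b|Z|}2+\sum_{u\in A_z}f_z(S_u)-td|Z|\ge\sum_{u\in A_z}f_z(S_u).$$
Property 2 holds for the constant $Lt$ and for each $\Phi(\cdot,Z)$, so it holds for $H$ by Fact 2.1. Property 3 follows by applying (2) to a minimizing $Z$. ∎

We now move $H$ from slots to blocks. For $Y\in\mathbb Z_q^U$ and $S\subseteq X\times I$, define $S^Y\subseteq U\times I$ by its slices:
$$(S^Y)_u:=S_{Y[u]}.$$

**Lemma 3.6 (Rebuilding the roof).** Let $(f_z)$, $g$, and $H$ be as in Lemma 3.5, and let $T$ be a good table. Then the functions
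$$F_y(S):=H\big(S^{T(y)}\big),\qquad y\in[K],$$
form an $(Lt)$-system on $X\times I$.

*Proof.* The map $S\mapsto S^Y$ preserves unions, intersections, and the empty set. Hence each $F_y$ is a polymatroid bounded by $Lt$. It remains to find a roof.

Let $\varphi(S)=\sum_{x\in X}g(S_x)$, which is a polymatroid. Property 2 and (G1) give $F_y\preceq3\Lambda\varphi$. Put $\lambda=3\Lambda\tau$, and define
$$\Psi_J(S)=\kappa Lt-\sum_{y\in J}\big(Lt-F_y(S)\big)\quad(J\subseteq[K]),\qquad G(S)=\min\Big\{\lambda\varphi(S),\ \min_{|J|\le\tau}\Psi_J(S)\Big\}.$$
Each $\Psi_J$ is monotone and submodular, and $\Psi_J\preceq\lambda\varphi$ when $|J|\le\tau$. The function $G$ is integral and monotone, and it is nonnegative because $\kappa\ge\tau$. Moreover, $G(\emptyset)=0$ and $G\le\Psi_\emptyset=\kappa Lt$.

*Larger sets $J$ do not lower the minimum.* We claim that
$$G(S)\le\Psi_J(S)\qquad\text{whenever }|J|\le2\tau.\tag{4}$$
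Call $y$ *deficient* if $F_y(S)<Lt$. Deleting the other indices from $J$ does not change $\Psi_J(S)$. So (4) holds if $J$ has at most $\tau$ deficient indices.

Otherwise, let $J_0$ consist of $\tau$ deficient indices. For each $y\in J_0$, Property 3 gives a set $Z_y$ of size at most $2\gamma$ with
$$\sum_{u\notin A(Z_y)}g\big(S_{T(y)[u]}\big)<Lt .$$
By (G2), all but at most $4\gamma\tau$ blocks appear in one of these $\tau$ sums. Each remaining block contributes at most $\kappa t$ to $\varphi(S)$. Since $L\ge4\gamma\kappa$,
$$\varphi(S)\le\tau Lt+4\gamma\tau\kappa t\le2\tau Lt .$$
Consequently $G(S)\le\lambda\varphi(S)\le6\Lambda\tau^2Lt\le(\kappa-2\tau)Lt\le\Psi_J(S)$, which proves (4).

*The function $G$ is submodular.* Take two sets $S$ and $S'$, and consider which terms attain their minima.

- If both are attained by $\lambda\varphi$, use the submodularity of $\varphi$.
- Suppose $G(S)=\lambda\varphi(S)$ and $G(S')=\Psi_J(S')$ with $|J|\le\tau$. Then
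$$\Psi_J(S\cup S')-\Psi_J(S')\le\Psi_J(S)-\Psi_J(S\cap S')\le\lambda\varphi(S)-\lambda\varphi(S\cap S').$$
Hence $G(S)+G(S')\ge\Psi_J(S\cup S')+\lambda\varphi(S\cap S')\ge G(S\cup S')+G(S\cap S')$.
- Suppose $G(S)=\Psi_J(S)$ and $G(S')=\Psi_{J'}(S')$ with $|J|,|J'|\le\tau$. Then
$$\Psi_J(S)+\Psi_{J'}(S')\ge\Psi_{J\cap J'}(S\cup S')+\Psi_{J\cup J'}(S\cap S').$$
Indeed, the constant terms agree. For $y\in J\cap J'$ we use the submodularity of $F_y$, and for $y$ in exactly one of $J,J'$ we use its monotonicity. By (4), the right side is at least $G(S\cup S')+G(S\cap S')$.

*The function $G$ dominates each $F_y$.* Fix $y$. We have $\Psi_{J\cup\{y\}}\le\Psi_J$ for every $J$. Together with (4), this shows that $G$ is also the minimum of $\lambda\varphi$ and the functions $\Psi_J$ with $y\in J$ and $|J|\le\tau+1$. Subtracting $F_y$ from any of these leaves a monotone function. By Fact 2.1, $F_y\preceq G$. ∎

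#### Creation of the auction instance

For $j\in[r+1]$, let $I_j=X^{r+1-j}\times\mathbb Z_\gamma$ and $t_j=L^{r+1-j}$. We write the elements of $I_j$ as $(x_j,\dots,x_r,a)$. Thus $I_1=M$, and $I_j=X\times I_{j+1}$ for $j\le r$.

> **Part (2) of the protocol.** Call player $i$ *good* if $T^i_1,\dots,T^i_r$ are all good. A player who is not good takes $v_i\equiv0$. A good player does the following.
>
> (i) For $y\in[K]$ and $S\subseteq I_{r+1}$, let $f^i_{r+1,y}(S)=1$ if $T^i_{r+1}(y)\in S$, and $0$ otherwise. This is a $1$-system with roof $g(S)=|S|\le\gamma\le\kappa$.
>
> (ii) For $j=r,\dots,1$, apply Lemma 3.6 to the system $(f^i_{j+1,z})_z$ and the table $T^i_j$. This gives a $t_j$-system $(f^i_{j,y})_y$ on $I_j$.
>
> (iii) Let $v_i(S)=\min_{S'\subseteq S}\big(f^i_{1,1}(S')+|S\setminus S'|\big)$.

By Proposition 2.2, every $v_i$ is a matroid rank function. It depends only on the input of player $i$.

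In an allocation, call an item a *hit* if it is given to a player $i$ and its last coordinate equals $Y^i_{r+1}$. The main lemma of this subsection says that high welfare is available when $\beta=1$, and that it can only come from hits.

**Lemma 3.7.**

1. For either value of $\beta$, every allocation has welfare at most (number of hits) $+\ 2rm_0/\gamma$.
2. If $\beta=1$ and all players are good, then $\mathrm{opt}=m_0$.

The proof needs some notation. For $j\in[r]$, let
$$B^i_j=\{Y^i_j[u]:u\in A_{z_j}\},\qquad D_j=\{\sigma_j[u]:u\in U\}.$$
For $j\in[r+1]$, let $O^i_j=B^i_j\times\dots\times B^i_r\times\{Y^i_{r+1}\}\subseteq I_j$. Call $(x_j,\dots,x_r,a)\in I_j$ *pooled* if $x_l\in D_l$ for some $l\in\{j,\dots,r\}$.

**Claim 3.8.** Let $i$ be a good player, $j\in[r+1]$, and $S\subseteq I_j$. Then $f^i_{j,z_{j-1}}(S)\ge|S\cap O^i_j|$. If $S$ has no pooled elements, then also
$$f^i_{j,z_{j-1}}(S)\le|S\cap O^i_j|+(r+1-j)\cdot t_j/\gamma .$$

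*Proof.* We use downward induction on $j$. For $j=r+1$, both bounds are equalities, because $T^i_{r+1}(z_r)=Y^i_{r+1}$.

Let $j\le r$, and write $Y=Y^i_j=T^i_j(z_{j-1})$. Then $f^i_{j,z_{j-1}}(S)=H(S^Y)$, where $H$ is the function that Lemma 3.5 builds from $(f^i_{j+1,z})_z$. The $L$ blocks $Y[u]$ with $u\in A_{z_j}$ lie in different rows and form $B^i_j$. Hence
$$|S\cap O^i_j|=\sum_{u\in A_{z_j}}\big|S_{Y[u]}\cap O^i_{j+1}\big|.\tag{5}$$
By monotonicity and Property 1 of Lemma 3.5,
$$H(S^Y)\ge H\big(S^Y\cap(A_{z_j}\times I_{j+1})\big)\ge\sum_{u\in A_{z_j}}f^i_{j+1,z_j}\big(S_{Y[u]}\big).$$
The lower bound now follows from the induction hypothesis and (5).

Suppose that $S$ has no pooled elements. For $u\notin A_{z_j}$ we have $Y[u]=\sigma_j[u]\in D_j$, so $S_{Y[u]}=\emptyset$. Thus $S^Y\subseteq A_{z_j}\times I_{j+1}$. No slice of $S$ has a pooled element either. Property 1 and the induction hypothesis give
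$$H(S^Y)\le\sum_{u\in A_{z_j}}\Big(\big|S_{Y[u]}\cap O^i_{j+1}\big|+\frac{(r-j)\,t_{j+1}}{\gamma}\Big)+\frac{t_j}{\gamma}.$$
By (5) and $t_j=Lt_{j+1}$, this is the claimed upper bound. ∎

*Proof of Lemma 3.7.* Let $D\subseteq M$ be the set of pooled items. Since $|D_j|\le Lk=|X|/\gamma$, we have $|D|\le rm_0/\gamma$. For a good player, take $S'=S\setminus D$ in the definition of $v_i$ and apply Claim 3.8 with $j=1$. This gives
$$v_i(S)\le|S\cap O^i_1|+|S\cap D|+rL^r/\gamma .$$
The inequality is trivial for the other players. Now sum it over the bundles of an allocation. The first terms count only hits, the second terms add up to at most $|D|$, and the third terms add up to $rm_0/\gamma$. This proves the first statement.

For the second statement, let $u_\ell$ be the slot of $A_{z_j}$ in row $\ell$. Then $B^i_j=\{(\ell,\sigma_j(u_\ell)+i_j):\ell\in[L]\}$, and these sets partition $X$ as $i_j$ ranges over $\mathbb Z_q$. Likewise, $\theta+i_{r+1}$ ranges over $\mathbb Z_\gamma$. So the bundles $O^i_1$ partition $M$.

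By Claim 3.8, $f^i_{1,1}(S')\ge|S'|$ for all $S'\subseteq O^i_1$, and hence $v_i(O^i_1)=|O^i_1|$. This allocation has welfare $m_0$. No allocation has more, since $v_i(S)\le|S|$. ∎

#### Running the auction protocol

> **Part (3) of the protocol.** The players run $\mathcal A$, with player $i$ acting as a bidder with valuation $v_i$.

Once the coins of $\mathcal A$ are fixed, this is a deterministic $r$-round protocol with $C$-bit messages. So Proposition 2.4 applies to it.

**Claim 3.9.** All players are good with probability at least $1-1/m$. The error in Proposition 2.4 satisfies $\varepsilon\le1/m$.

*Proof.* We have $r\le2^r\le n\le m$. Each table is uniform, so by Claim 3.3 some player fails to be good with probability at most $2nr/K\le1/m$. Also, $2nrC+\log_2K\le22m^2C$. Therefore $\varepsilon\le3m^2\sqrt{22/m^{18}}\le1/m$. ∎

### 3.2 Finishing the Proof of Theorem 1

*Proof of Theorem 1.* Suppose first that $\mathcal A$ has guarantee (a). Draw the input from $\mathsf{SPC}_1$ and fix the coins of $\mathcal A$. The transcript determines the allocation. An item given to player $i$ is a hit exactly when its last coordinate is $\theta+i_{r+1}$. If $\theta$ were independent of the transcript, this would have probability $1/\gamma$. By Proposition 2.4 and Claim 3.9, the expected number of hits is therefore at most
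$$m_0/\gamma+\varepsilon m_0\le2m_0/\gamma .$$
By Lemma 3.7, the expected welfare is at most $4rm_0/\gamma$, and this remains true after averaging over the coins. On the other hand, Lemma 3.7 and Claim 3.9 give $\mathbb E[\mathrm{opt}]\ge m_0/2$. Hence $\alpha\ge\gamma/(8r)$.

Suppose next that $\mathcal A$ has guarantee (b), and assume that $\alpha<\gamma/(3r)$. Consider the event that its output exceeds $3rm_0/\gamma$.

- Under $\mathsf{SPC}_0$, every hit has last coordinate $\theta$, so any allocation has at most $m_0/\gamma$ hits. Lemma 3.7 gives $\mathrm{opt}\le3rm_0/\gamma$. The event thus has probability at most $1/3$.
- Under $\mathsf{SPC}_1$, we have $\mathrm{opt}=m_0$ with probability at least $1-1/m$. The event thus has probability at least $2/3-1/m$.

By Proposition 2.4, these two probabilities differ by at most $2\varepsilon\le2/m$. This is a contradiction, because $\gamma\ge3$ forces $m>9$.

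In both cases $\alpha\ge\gamma/(8r)$. Finally, $\gamma\ge m^{1/(9r+1)}/(14\Lambda)$ and $\Lambda=O(\log(mC))$, which gives the stated bound. ∎

## Appendix A: The Lower Bound for Shared Pointer Chasing

We prove Proposition 2.4 by comparing the real transcript with a simulated one, whose first $j$ rounds use only the first $j$ pointers and masks. All distances are total variation distances. Logarithms and the entropy $\mathbb H$ are in base two.

**Notation.** Fix $\beta$ and a deterministic protocol. Let $W=(z_1,\dots,z_r,\sigma_1,\dots,\sigma_r,\theta)$, and let $\Pi_j$ be the transcript of the first $j$ rounds.

The *$j$-view* of player $i$ is $(z_1,\dots,z_{j-1},Y^i_1,\dots,Y^i_j)$. Let $Q^i_j$ be the set of inputs $(T_1,\dots,T_{r+1})$ with $T_l(z_{l-1})=Y^i_l$ for all $l\le j$. This set is determined by the $j$-view. Definition 2.3 gives two facts.

- **(U1)** Given $W$, the inputs are independent, and the input of player $i$ is uniform on $Q^i_{r+1}$.
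- **(U2)** For each $i$ and $j\le r$, the tuple $(z_j,\dots,z_r,Y^i_{j+1},\dots,Y^i_{r+1})$ is uniform and independent of $(z_1,\dots,z_{j-1},\sigma_1,\dots,\sigma_{j-1},Y^i_j)$. In particular, given its $j$-view, the input of player $i$ is uniform on $Q^i_j$.

For a transcript $\pi$ of $j-1$ rounds, let $R^i(\pi)$ be the set of inputs on which player $i$ writes each of its messages in $\pi$, given the earlier rounds of $\pi$. Then $\Pi_{j-1}=\pi$ exactly when every player's input lies in its set $R^i(\pi)$.

### A.1 The Simulated Transcript

Given $W$ and $\pi$, define two distributions on the round-$j$ message of player $i$ after $\pi$:

- $p_i$ is the distribution of this message for a uniform input from $R^i(\pi)\cap Q^i_{r+1}$;
- $\tilde p_i$ is its distribution for a uniform input from $R^i(\pi)\cap Q^i_j$.

If the relevant set is empty, we use the all-zero message. By (U1), the real round-$j$ messages given $W$ and $\Pi_{j-1}=\pi$ are independent with distributions $p_i$.

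Let $\widetilde\Pi_0$ be empty. Obtain $\widetilde\Pi_j$ from $\pi=\widetilde\Pi_{j-1}$ by drawing the messages independently from the distributions $\tilde p_i$. Then $\widetilde\Pi_j$ is a function of $z_1,\dots,z_j$, of $\sigma_1,\dots,\sigma_j$, and of fresh randomness. In particular, $\widetilde\Pi_r$ is independent of $\theta$, and its distribution $\nu$ does not depend on $\beta$.

Let $\varepsilon_j$ be the distance between $(W,\Pi_j)$ and $(W,\widetilde\Pi_j)$. It suffices to show that $\varepsilon_r\le\varepsilon$.

### A.2 The Error in One Round

Fix $j\in[r]$, and put
$$\delta=2^{-nrC}/K,\qquad\Delta=2nrC+\log K,\qquad\eta=\sqrt{\Delta/K}.$$
Call player $i$ *thin* at $(W,\pi)$ if $|R^i(\pi)\cap Q^i_j|<\delta\,|Q^i_j|$. This depends only on $\pi$ and the $j$-view of $i$.

**Claim A.1.** Player $i$ is thin at $(W,\Pi_{j-1})$ with probability at most $1/K$.

*Proof.* Condition on the $j$-view of $i$. Suppose that $i$ is thin for a transcript $\pi$. By (U2), its input lies in $R^i(\pi)$ with probability less than $\delta$. So $\Pi_{j-1}=\pi$ also has probability less than $\delta$. There are at most $2^{nrC}$ transcripts. ∎

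**Claim A.2.** In the simulation, condition on any values of $\pi=\widetilde\Pi_{j-1}$ and of the $j$-view of $i$ for which $i$ is not thin. Then the expected distance between $p_i$ and $\tilde p_i$ is at most $2\eta$.

*Proof.* The transcript $\widetilde\Pi_{j-1}$ uses only the first $j-1$ pointers and masks. So by (U2), the tuples $w=(z_j,\dots,z_r)$ and $y=(Y^i_{j+1},\dots,Y^i_{r+1})$ remain independent and uniform under the conditioning.

Independently of $(w,y)$, draw $T=(T_1,\dots,T_{r+1})$ uniformly from $R^i(\pi)\cap Q^i_j$. Let $\mu$ be the round-$j$ message of player $i$ on input $T$, and let
$$V_w=\big(T_{j+1}(w_j),\dots,T_{r+1}(w_r)\big).$$
Then $\tilde p_i$ is the distribution of $\mu$. For given $(w,y)$, the distribution $p_i$ is that of $\mu$ conditioned on $V_w=y$, whenever this event is possible.

Let $h$ be the logarithm of the number of possible values of $y$. The set $Q^i_j$ is a product set that does not restrict $T_{j+1},\dots,T_{r+1}$. Since $i$ is not thin and $\mu$ has $C$ bits,
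$$\mathbb H(T_{j+1},\dots,T_{r+1}\mid\mu)\ge Kh-\log(1/\delta)-C\ge Kh-\Delta .$$
For any fixed $w$, the $K$ cyclic shifts $w+(s,\dots,s)$ together read every entry of these tables exactly once. Subadditivity of entropy, followed by averaging over $w$, gives
$$\mathbb H(V_w\mid\mu,w)\ge h-\Delta/K .$$
Equivalently, the KL divergence of $(w,V_w,\mu)$ from $(w,y,\mu)$ is at most $\Delta/K$. By Pinsker's inequality, these triples are within distance $\eta$.

In particular, $(w,V_w)$ and $(w,y)$ are within distance $\eta$. Extend each pair by a message drawn from the corresponding distribution $p_i$. The first extension is distributed as $(w,V_w,\mu)$. Call the second $(w,y,\mu')$. These two triples are also within distance $\eta$.

By the triangle inequality, $(w,y,\mu')$ and $(w,y,\mu)$ are within distance $2\eta$. That distance is exactly the expected distance between $p_i$ and $\tilde p_i$. ∎

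*Proof of Proposition 2.4.* Extending both $(W,\Pi_{j-1})$ and $(W,\widetilde\Pi_{j-1})$ by the real distributions $p_i$ leaves them within distance $\varepsilon_{j-1}$. So $\varepsilon_j$ is at most $\varepsilon_{j-1}$ plus the expected distance between $\bigotimes_i p_i$ and $\bigotimes_i\tilde p_i$, where the expectation is over $(W,\widetilde\Pi_{j-1})$.

By Claim A.1, some player is thin at $(W,\widetilde\Pi_{j-1})$ with probability at most $n/K+\varepsilon_{j-1}$. On this event we bound the distance by $1$. Otherwise, we bound it by the sum of the distances between the factors and apply Claim A.2. Since $1/K\le\eta$,
$$\varepsilon_j\le2\varepsilon_{j-1}+n/K+2n\eta\le2\varepsilon_{j-1}+3n\eta .$$
As $\varepsilon_0=0$, we conclude that $\varepsilon_r\le3\cdot2^r n\eta=\varepsilon$. ∎
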